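\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\im}{Im}

\title[Meridian lengths of hyperbolic knots]{Meridian lengths of hyperbolic knots\\ and horoball packings of planar surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{hyperbolic knot, meridian length, fully augmented link, circle packing, Dehn filling.}
\subjclass[2020]{Primary: 57K32; Secondary: 57K10, 52C26.}

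\begin{document}

\begin{abstract}
We disprove the conjecture that the meridian of a hyperbolic knot in the $3$-sphere has length at most $4$. More precisely, we prove that the supremum of these lengths equals a constant $\Lambda$ defined by horoball packings of punctured spheres, that the lengths accumulate at every point of $[2,\Lambda]$, and that $5.82<\Lambda<5.995$. Thus the bound from the $6$-theorem is nearly attained by knots in the $3$-sphere, but is not sharp. The same statements hold for knots in any closed orientable $3$-manifold that is not aspherical. The knots are built by extending the right-angled checkerboard decomposition of a fully augmented link complement to a manifold that contains a prescribed cusp, and then regluing along thrice-punctured spheres.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The complement of a hyperbolic knot $K\subset\Sp^3$ has a largest embedded horoball neighborhood of its cusp, and the boundary of this neighborhood is a flat torus. The length of a meridian of $K$ on this torus is the \textit{meridian length} of $K$. By Mostow--Prasad rigidity it is a knot invariant. Filling along the meridian gives back $\Sp^3$, so the $6$-theorem of Agol \cite{Agol} and Lackenby \cite{Lackenby} bounds this invariant by $6$. In this paper, we study how large it can actually be.

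Earlier work points to an answer well below $6$. Adams--Colestock--Fowler--Gillam--Katerman \cite{ACFGK} showed that alternating knots have meridian length less than $3$, and that a knot with $c$ crossings has meridian length at most $6-7/c$. Purcell \cite{Purcell} proved that a large class of highly twisted knots has meridian length less than $4$, and exhibited families whose meridian lengths approach $4$ from below. It has been conjectured that \textit{every hyperbolic knot in $\Sp^3$ has meridian length at most $4$}; see Burton--Kalfagianni \cite{BK}, who verify this bound for further families, and the discussion in Hoffman--Purcell \cite{HP}. We are not aware of any earlier example exceeding $4$, or of any uniform upper bound below $6$. Our first result supplies both.

\begin{thm}\label{thm:main}
There are infinitely many hyperbolic knots in $\Sp^3$ with meridian length greater than $5.82$. Every hyperbolic knot in $\Sp^3$ has meridian length less than $5.995$.
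\end{thm}

Behind Theorem \ref{thm:main} is an exact reduction of the problem to dimension two. By a \textit{planar surface} we mean a complete hyperbolic surface $\Sigma$ of finite area that is homeomorphic to a sphere with labeled punctures $p_0,p_1,\dots,p_m$, where $m\ge2$. Let $\ell(\Sigma)$ be the largest $\ell$ for which $p_1,\dots,p_m$ have embedded, pairwise disjoint, open horocusps, each with boundary length $\ell$. Nothing is required at $p_0$. Set
\[
\Lambda=\sup\{\ell(\Sigma) : \Sigma \text{ is a planar surface}\}.
\]
The reduction does not depend on the ambient manifold being $\Sp^3$.

\begin{thm}\label{thm:reduction}
Let $Y$ be a closed, connected, orientable $3$-manifold.
\begin{enumerate}
\item Every number in $[2,\Lambda]$ is the limit of the meridian lengths of a sequence of distinct hyperbolic knots in $Y$.
\item If $\pi_1(Y)$ is finite or $\pi_2(Y)\neq0$, then every hyperbolic knot in $Y$ has meridian length at most $\Lambda$.
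\end{enumerate}
In particular, the supremum of the meridian lengths of hyperbolic knots in $\Sp^3$ is exactly $\Lambda$.
\end{thm}

Part (ii) is read off from Agol's proof of the $6$-theorem, and the new content is part (i). The closest earlier result is due to Hoffman--Purcell \cite{HP}. They showed that finding the longest slope with a \emph{reducible} filling is equivalent to a horoball packing problem on planar surfaces, and they constructed reducible fillings along slopes of length approaching $10/\sqrt3=5.7735\ldots$. In Theorem \ref{thm:reduction} the filled manifold is prescribed in advance, and it need not contain any essential surface.

It remains to estimate $\Lambda$. We do not determine its exact value, but we prove the following.

\begin{thm}\label{thm:bounds}
We have $5.82<\Lambda\le 6-\frac{4}{749}<5.995$.
\end{thm}

Theorem \ref{thm:main} follows at once from Theorems \ref{thm:reduction} and \ref{thm:bounds}. These theorems also show that every lens space, every small Seifert fibered space and every reducible manifold is obtained by filling a one-cusped hyperbolic manifold along a slope longer than $5.82$. In the reducible case this goes past the value $10/\sqrt3$ of \cite{HP}.

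Our construction grows out of the geometry of \textit{fully augmented links} (FALs), introduced by Agol and Thurston in the appendix of \cite{L2004}, in the form used by Meyer--Millichap--Trapp \cite{MMT}. There, a circle packing determines two mirror image right-angled polyhedra $P_\pm$ with white and shaded faces. Gluing corresponding white faces turns the shaded triangles into thrice-punctured spheres. Since these surfaces are rigid, they can be reglued in many ways, and the resulting \textit{polyhedral partners} of \cite[Section 2.3]{MMT} have different topology but the same geometric pieces. We use this freedom to separate the geometry of a cusp from the topology of the ambient manifold. In an ordinary FAL the knot runs through the ideal vertices of $P_\pm$, which keeps its meridian short. Here, the knot is placed in the interior of $P_+$, far from all of the faces, where its cusp can be modeled on any planar surface.

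We rely on several other ideas from the literature. The circle packings come from a theorem of Brooks \cite{Brooks}, which Fuchs--Purcell--Stewart \cite{FPS} used to build FALs with a prescribed geometric limit. Capping off thrice-punctured spheres, and removing the new cusps by canceling surgeries on parallel curves, follows Purcell--Souto \cite{PS}. In \cite{FPS} and \cite{PS} the knot lies outside the region whose geometry is prescribed, and it is needed there to make the manifold hyperbolic. The new point is that this job can be given to a single crossing circle, which is later removed by twisting; see Remark \ref{rem:cable}.

The rest of the paper has four sections. Section \ref{sec:background} collects the tools that we cite. In Section \ref{sec:decomp}, we pass from a planar surface to a hyperbolic manifold bounded by thrice-punctured spheres. In Section \ref{sec:knots}, we place this manifold in a link complement and prove Theorem \ref{thm:reduction}. Section \ref{sec:packings}, which is independent of the others, proves Theorem \ref{thm:bounds}.

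\section{Cusps, circle packings, and thrice-punctured spheres}\label{sec:background}

We fix conventions for slope lengths in Section \ref{subsec:slopes}, state the theorem of Brooks in Section \ref{subsec:brooks}, and recall how to produce and glue thrice-punctured spheres in Section \ref{subsec:pants}. Throughout, $\HH^3=\{(z,t):z\in\C,\ t>0\}$, and Kleinian groups are torsion-free and non-elementary.

\subsection{Slope lengths}\label{subsec:slopes}

Let $\mu$ be a slope on a rank two cusp of $M=\HH^3/\Gamma$. We write $\ell_M(\mu)$ for the length of $\mu$ on the largest embedded horocusp about this one cusp, ignoring any other cusps. We say that $\Gamma$ is \textit{normalized} if the cusp is at $\infty$ and $\mu$ acts as $z\mapsto z+1$. Let $c(\gamma)$ denote the lower left entry of $\gamma\in\PSL_2(\C)$, which is defined up to sign. If $c(\gamma)\ne0$, then $\gamma$ takes the horoball $\{t>h\}$ to a horoball of diameter $1/(h|c(\gamma)|^2)$. For normalized $\Gamma$, it follows that
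\begin{equation}\label{eq:length}
\ell_M(\mu)=\min\{|c(\gamma)| : \gamma\in\Gamma,\ c(\gamma)\neq0\}.
\end{equation}

\begin{lem}\label{lem:continuity}
Suppose that normalized groups $\Gamma_n$ converge geometrically to a normalized group $\Gamma$, and that their stabilizers of $\infty$ converge to that of $\Gamma$. Then the lengths of $\mu$ in $\HH^3/\Gamma_n$ converge to the length of $\mu$ in $\HH^3/\Gamma$.
\end{lem}

\begin{proof}
An element realizing \eqref{eq:length} for $\Gamma$ is a limit of elements of $\Gamma_n$, which bounds the upper limit. Conversely, let $\gamma_n$ realize \eqref{eq:length} for $\Gamma_n$. The numbers $|c(\gamma_n)|$ are bounded above, and they are at least $1$ by Shimizu's lemma. After multiplying $\gamma_n$ on both sides by translations in $\Gamma_n$, the points $\gamma_n(\infty)$ and $\gamma_n^{-1}(\infty)$ are bounded. Then $\gamma_n$ is a bounded sequence, and each of its limit points is an element of $\Gamma$ with $c\ne0$. This bounds the lower limit.
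\end{proof}

We apply Lemma \ref{lem:continuity} in two standard situations: quasiconformal deformations with dilatation tending to $1$, and Dehn fillings of the other cusps of a finite volume manifold along slopes whose lengths tend to infinity \cite{Thurston}.

\subsection{Circle packings}\label{subsec:brooks}

Let $\Gamma$ be geometrically finite, with domain of discontinuity $\Omega\neq\emptyset$. A \textit{horodisk} is a closed round disk that lies in $\Omega$ except for one rank one parabolic fixed point on its boundary, and whose interior covers an embedded neighborhood of a puncture of $\Omega/\Gamma$. A \textit{configuration} for $\Gamma$ is a $\Gamma$-invariant family of closed round disks with disjoint interiors. It consists of one orbit of horodisks for each puncture of $\Omega/\Gamma$, together with finitely many orbits of disks contained in $\Omega$. Its \textit{interstices} are the components of the complement of these disks in $\Omega$. A \textit{circle packing} is a configuration whose interstices are all curvilinear triangles.

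\begin{thm}[Brooks \cite{Brooks}]\label{thm:brooks}
Let $\mathcal D$ be a configuration for a geometrically finite group $\Gamma$.
\begin{enumerate}
\item For every $r>0$, one can enlarge $\mathcal D$ to a configuration whose interstices are triangles and quadrilaterals, so that all of the new disks and all of the interstices have spherical diameter less than $r$.
\item Suppose that the interstices of $\mathcal D$ are triangles and quadrilaterals. Then there are quasiconformal homeomorphisms $f_n$ of the sphere, converging uniformly to the identity and with dilatation tending to $1$, such that $\Gamma_n=f_n\Gamma f_n^{-1}$ is Kleinian and $f_n(\mathcal D)$ is a configuration that can be enlarged to a circle packing for $\Gamma_n$.
\end{enumerate}
\end{thm}

These are the two steps by which Brooks proves that a small deformation of $\Gamma$ is contained in a lattice; see also \cite[Chapter 13]{Kapovich} and \cite[Section 2]{FPS}. The deformation in (ii) is a deformation of the group generated by $\Gamma$ and the reflections in the disks of $\mathcal D$. This is why the given disks stay round and keep their tangencies.

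\subsection{Thrice-punctured spheres}\label{subsec:pants}

A thrice-punctured sphere carries a unique complete hyperbolic metric of finite area, and every homeomorphism between two of them is isotopic to an isometry. So two finite volume hyperbolic manifolds bounded by totally geodesic thrice-punctured spheres can be glued geometrically, in any isotopy class; compare Adams \cite{Adams}. The result is complete, because the gluing isometries preserve the lengths of horocycles and therefore match up horospherical cross sections of the annular cusps. We obtain pieces to glue from the following.

\begin{thm}[Myers \cite{Myers}, Thurston \cite{Morgan}]\label{thm:myers}
Let $E$ be a compact, connected, orientable $3$-manifold with no sphere in its boundary.
\begin{enumerate}
\item Every properly embedded arc in $E$ is homotopic, relative to its endpoints, to an embedded arc whose exterior $O$ is irreducible, boundary irreducible, atoroidal, and anannular.
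\item Suppose that the boundary of such an $O$ consists of tori and one surface $F$ of genus at least two, and let $\Pi$ be a pants decomposition of $F$. Then the complement in $O$ of $\Pi$ and the tori has a complete hyperbolic metric of finite volume with totally geodesic boundary $F\setminus\Pi$.
\end{enumerate}
\end{thm}

\section{Geometric decomposition around a prescribed cusp}\label{sec:decomp}

Fix a planar surface $\Sigma$ with punctures $p_0,\dots,p_m$, and put $\ell=\ell(\Sigma)$. In Section \ref{subsec:seed}, we join the cusps $p_1,\dots,p_m$ into a single rank two cusp of an infinite volume manifold. In Section \ref{subsec:faces}, we cut this manifold down to a right-angled piece $P_+$ and double it.

\subsection{Joining the cusps}\label{subsec:seed}

We begin with the topological model. View $\Sigma$ as the interior of a disk $D$ with the points $p_1,\dots,p_m$ removed, so that $\partial D$ corresponds to $p_0$. Choose disjoint small disks $E_i\subset D$ about the points $p_i$. Let $V$ be the orientable handlebody obtained from $D\times[-1,1]$ by identifying $(E_i,p_i)\times\{1\}$ with $(E_{i+1},p_{i+1})\times\{-1\}$, where the indices $1,\dots,m$ are read cyclically. The arcs $\{p_i\}\times[-1,1]$ join up to form a knot $K\subset V$, whose meridian we call $\mu$. The curve $C=\partial D\times\{0\}$ lies on $\partial V$ and is a crossing circle around $m$ strands of $K$.

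\begin{prop}\label{prop:seed}
There is a geometrically finite manifold $N=\HH^3/\Gamma$ such that $(\HH^3\cup\Omega)/\Gamma$ is homeomorphic to $V\setminus(K\cup C)$. Its only cusps are a rank two cusp at $K$ and a rank one cusp at $C$, and $\ell_N(\mu)=\ell$.
\end{prop}

\begin{proof}
Let $G<\PSL_2(\R)$ uniformize $\Sigma$, and let $G$ act on $\HH^3$. The horocusps of length $\ell$ at $p_1,\dots,p_m$ extend to a $G$-invariant family of disjoint open horoballs in $\HH^3$. For each of these horoballs, conjugate within $\PSL_2(\R)$ to obtain coordinates in which it is $\{t>1\}$ and its stabilizer is generated by $z\mapsto z+\ell$. Associate to it the two half-spaces $\{\im z>2\}$ and $\{\im z<-2\}$.

In these coordinates, every other horoball of the family has diameter at most $1$. Its two half-spaces therefore lie over disks of diameter at most $1/2$ that are tangent to $\R$. It follows that all of the half-spaces are disjoint, that those associated to different horoballs are a definite distance apart, and that each horoball meets only its own two half-spaces.

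Remove all of the half-spaces and take the quotient by $G$. With its boundary at infinity included, the result is $\Sigma\times[-1,1]$, and its totally geodesic boundary consists of the $2m$ annuli $(\operatorname{int}E_i\setminus p_i)\times\{\pm1\}$. Glue the annulus $\{\im z=2\}$ at $p_i$ to the annulus $\{\im z=-2\}$ at $p_{i+1}$ by the translation $z\mapsto z-4\sqrt{-1}$, and call the resulting manifold $N$.

What remains of the horoball at $p_i$ is the slab $\{|\im z|\le2,\ t>1\}$ modulo $z\mapsto z+\ell$. These $m$ slabs are glued cyclically into an embedded rank two horocusp, bounded by a rectangular torus with sides $\ell$ and $4m$. Outside any smaller horocusp, distinct gluing planes are a definite distance apart, so $N$ is complete. Starting from a finite-sided fundamental polygon for $G$, the construction gives a finite-sided fundamental polyhedron for $N$. Hence $N$ is geometrically finite, with the stated topology and cusps. Finally, two of the original horoballs are tangent, by the maximality of $\ell(\Sigma)$. So the horocusp is maximal and $\ell_N(\mu)=\ell$.
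\end{proof}

\subsection{White and shaded faces}\label{subsec:faces}

Let $(\overline V,\overline K)$ be a mirror image of $(V,K)$. The next proposition is our analogue of a FAL complement cut open along its crossing disks. It will be essential that $C$ is one of the cusps on the boundary.

\begin{prop}\label{prop:X}
Let $0<\epsilon<\ell$. There is a handlebody $W$, obtained by gluing $V$ to $\overline V$ along finitely many disjoint disks in $\partial V\setminus C$, and a pants decomposition $\Pi$ of $\partial W$ containing $C$, with the following properties.
\begin{enumerate}
\item The manifold $X=W\setminus(K\cup\overline K\cup\Pi)$ has a complete hyperbolic metric of finite volume with totally geodesic boundary $\partial W\setminus\Pi$.
\item The interior of $X$ contains an embedded horocusp at $K$ on which $\mu$ has length $\ell-\epsilon$.
\item The normalized holonomy group of $X$ contains an element $\gamma$ with $0<|c(\gamma)|<\ell+\epsilon$.
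\end{enumerate}
\end{prop}

\begin{proof}
Normalize the group $\Gamma$ of Proposition \ref{prop:seed}, and let $B$ be the horoball $\{t\ge1/(\ell-\epsilon)\}$. Choose a compact set $Z\subset\partial B$ containing a neighborhood of a fundamental domain for the stabilizer of $\infty$. Choose $r>0$ so that the closed half-space over any round disk of spherical diameter less than $r$ misses $Z$.

\smallskip
\underline{Step 1: The circle packing.} Let $\zeta$ be a coordinate on the sphere in which the parabolic $C$ acts as $\zeta\mapsto\zeta+1$. For large $h$, the two half-planes $\{\pm\im\zeta\ge h-\frac12\}$ are horodisks about the two punctures of $\Omega/\Gamma$, and all of their translates have spherical diameter less than $r/8$. In each of these half-planes, place the \textit{chain} of disks of Euclidean diameter $1$ centered at the points $j\pm h\sqrt{-1}$, $j\in\Z$, and the horodisk $\{\pm\im\zeta\ge h+\frac12\}$. Note that each disk of a chain is tangent to its image under $C$. The translates of these disks form a configuration.

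Apply both parts of Theorem \ref{thm:brooks}, using the bound $r/8$ in part (i). Normalize the groups $\Gamma_n$, and fix $n$ large enough that the following hold.
\begin{itemize}
\item The map $f_n$ moves points by less than $r/16$.
\item The translates of $Z$ by the stabilizer of $\infty$ in $\Gamma_n$ cover $\partial B$.
\item The length of $\mu$ in $\HH^3/\Gamma_n$ differs from $\ell$ by less than $\epsilon$.
\end{itemize}
The last condition is possible by Lemma \ref{lem:continuity}. We obtain a circle packing for $\Gamma_n$ whose disks and interstices have diameter less than $r/4$. Each chain is still the orbit of a round disk that is tangent to its image under $C$. So, in a new coordinate $\zeta$, it is again a horizontal row of tangent disks of diameter $1$.

\smallskip
\underline{Step 2: The faces.} Discard the horodisks, together with any disks lying between a horodisk and its chain. Call the remaining disks \textit{white}. Their complement in $\Omega$ consists of triangles and of the regions beyond the chains. To each triangle, associate the round disk that contains it and whose boundary passes through its three vertices. To each region beyond a chain, associate the half-plane that contains it and is bounded by the line through the points of tangency of the chain. Call these disks and half-planes \textit{shaded}.

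As for a FAL, the shaded disks have disjoint interiors, and each shaded circle is orthogonal to the white circles that it crosses. At each point of tangency, two white circles and two shaded circles meet. The white and shaded disks together cover $\Omega$. Each shaded disk is contained either in the union of a triangle and its three adjacent white disks, or in the image under $f_n$ of a translate of one of the original half-planes $\{\pm\im\zeta\ge h-\frac12\}$. So all white and shaded disks have diameter less than $r$.

Remove from $\HH^3$ the open half-spaces over the white and shaded disks, and let $P_+$ be the quotient of the remaining convex set by $\Gamma_n$. This is a manifold with right-angled corners. Its white faces are ideal polygons. Its shaded faces are ideal triangles, along with two once-punctured ideal monogons, one at each end of the cusp $C$. The closure of $P_+$ meets $\Omega(\Gamma_n)/\Gamma_n$ only in the finitely many points of tangency, where $P_+$ has rectangular cusps. Hence $P_+$ has finite volume. Since $P_+$ is convex, the part that was removed is a collar, and $P_+$ is homeomorphic to $V\setminus(K\cup C)$ with the points of tangency deleted from $\partial V$.

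\smallskip
\underline{Step 3: Doubling.} Let $P_-$ be the mirror image of $P_+$, and let $X$ be obtained by gluing corresponding white faces. Because the dihedral angles are right angles, the boundary of $X$ is totally geodesic. Its components are the doubles of the shaded faces. The double of an ideal triangle is a thrice-punctured sphere, and so is the double of a once-punctured ideal monogon. Each rectangular cusp doubles to an annular cusp. The cusp $C$ and its mirror image meet only shaded faces, so they remain annular cusps of $X$.

After truncating the ideal vertices, the white faces are disjoint disks in $\partial V\setminus C$. Let $W$ be the union of $V$ and $\overline V$ along these disks, and let $\Pi$ consist of the cores of the annular cusps. This gives (i).

The removed half-spaces form a $\Gamma_n$-invariant family, and their closures all miss $Z$. So they miss $\partial B$, and therefore $B$. By the choice of $n$, the horoball $B$ covers an embedded horocusp, and this horocusp lies in the interior of $P_+$. This gives (ii). Part (iii) follows from \eqref{eq:length}, since the holonomy group of $X$ contains $\Gamma_n$.
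\end{proof}

\section{Knots with long meridians}\label{sec:knots}

Here, we prove Theorem \ref{thm:reduction}. We first glue $X$ to a second piece to form a hyperbolic link complement in $Y$, and then remove every component except $K$ by surgeries that do not change $Y$. We keep the notation of Section \ref{sec:decomp}.

\begin{prop}\label{prop:link}
Let $Y$ be a closed, connected, orientable $3$-manifold. There is a hyperbolic link
\[
L=K\cup\overline K\cup C\cup\bigcup_j\partial A_j\ \subset\ Y
\]
with the following properties.
\begin{enumerate}
\item The $A_j$ are pairwise disjoint embedded annuli, and $C$ bounds a disk disjoint from them.
\item The component $\overline K$ is an unknot, and it misses this disk and these annuli.
\item In $M=Y\setminus L$, the meridian of $K$ satisfies $|\ell_M(\mu)-\ell|\le\epsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha_j$ be the curves of $\Pi$ other than $C$. Choose $\delta>0$ so that $D\times[0,\delta]\subset V$ misses these curves and the gluing disks of Proposition \ref{prop:X}. Put $W_0=W\setminus(D\times(0,\delta))$. Thus $W$ is obtained from $W_0$ by attaching the $1$-handle $D\times[0,\delta]$.

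We first embed $W_0$ in $Y$. The pair $(V,K)$ embeds in a ball so that $K$ is the closure of the braid $\sigma_1\cdots\sigma_{m-1}$ and $V$ is a neighborhood of the union of $K$ with a disk spanning the braid axis. This closed braid is an unknot. Reflecting, we embed $\overline V$ in a ball in $Y$ so that $\overline K$ is unknotted. Now $V\setminus(D\times(0,\delta))$ consists of two balls glued along $m$ disks, so it is a handlebody. It is attached to $\overline V$ along disks, so $W_0$ is a boundary connected sum of $\overline V$ and a handlebody. Hence the embedding of $\overline V$ extends to $W_0$.

Let $A_j=\alpha_j\times[0,1]$ in a collar $\partial W_0\times[0,1]$ outside $W_0$, and let $\alpha_j'$ be its outer boundary curve. Let $E$ be the exterior in $Y$ of $W_0\cup\bigcup_j\alpha_j'$, which is connected. By Theorem \ref{thm:myers}(i), there is an arc $e\subset E$ joining the disks $D\times\{0\}$ and $D\times\{\delta\}$ whose exterior $O$ in $E$ is irreducible, boundary irreducible, atoroidal, and anannular. Embed the $1$-handle $D\times[0,\delta]$ as a regular neighborhood of $e$. This embeds $W$ in $Y$ and defines the link $L$.

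The handle may cross the annuli $A_j$ many times. However, $\overline K$ and the disk $D\times\{0\}$ bounded by $C$ are disjoint subsets of $W_0$, and $A_j$ meets $W_0$ only in $\alpha_j$. So (i) and (ii) hold.

The boundary of $O$ consists of $\partial W$ and the tori about the curves $\alpha_j'$. By Theorem \ref{thm:myers}(ii), the complement in $O$ of $\Pi$ and these tori is hyperbolic with totally geodesic boundary $\partial W\setminus\Pi$. Gluing it to $X$ as in Section \ref{subsec:pants} gives a complete hyperbolic metric of finite volume on $M$, in which $X$ is isometrically embedded. Proposition \ref{prop:X}(ii) gives $\ell_M(\mu)\ge\ell-\epsilon$, while Proposition \ref{prop:X}(iii) and \eqref{eq:length} give $\ell_M(\mu)\le\ell+\epsilon$.
\end{proof}

\begin{rem}\label{rem:cable}
Something must cross the annuli $A_j$ in order for $M$ to be hyperbolic, and here it is the handle along $e$. Topologically, this handle carries $m$ parallel strands of $K$. Geometrically, the piece $O$ sees only the boundary of the handle, which is part of the cusp $C$. Thus $e$ can be as complicated as we like without affecting the horocusp of $K$.
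\end{rem}

For the upper bound we use the following statement, which combines Lemmas 3.1 and 4.1 of \cite{Agol} with the proofs of Theorems 5.1 and 6.2 there.

\begin{thm}[Agol \cite{Agol}]\label{thm:agol}
Let $K$ be a hyperbolic knot in a closed orientable $3$-manifold $Y$ with $\pi_1(Y)$ finite or $\pi_2(Y)\ne0$, and let $H$ be an embedded horocusp in $Y\setminus K$. Then there is an essential pleated map to $Y\setminus K$ from a sphere $S$ with at least three punctures, which takes all but at most one of the punctures to nonzero multiples of the meridian. In the induced complete hyperbolic metric, the punctures of $S$ have disjoint embedded horocusps, each with boundary at least as long as the corresponding geodesic on $\partial H$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Part (ii) follows from Theorem \ref{thm:agol}. Take $H$ maximal, and label the exceptional puncture of $S$ (or any puncture, if there is none) by $p_0$. Then the meridian length is at most $\ell(S)\le\Lambda$.

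For part (i), fix $\Sigma$ and $\epsilon$, and let $L$ be the link of Proposition \ref{prop:link}. For $n\ge1$, perform the following surgeries:
\begin{itemize}
\item $1/n$ on $\alpha_j$ and $-1/n$ on $\alpha_j'$, in the framings given by $A_j$;
\item $1/n$ on $C$;
\item $1/n$ on $\overline K$.
\end{itemize}
The surgeries on $\partial A_j$ amount to a twist along $A_j$, and the surgery on $C$ amounts to a twist along its disk. The manifold that they produce is homeomorphic to $Y$, by a homeomorphism that is the identity outside disjoint neighborhoods of the annuli and the disk. These neighborhoods miss $\overline K$, so $\overline K$ is still an unknot, and the last surgery also returns $Y$. Thus $K$ becomes a knot $K_n\subset Y$ with meridian $\mu$.

The complement of $K_n$ is obtained by filling every cusp of $M$ except $K$, along slopes whose lengths tend to infinity. By Thurston's Dehn surgery theorem \cite{Thurston}, it is hyperbolic for large $n$, and these complements converge geometrically to $M$. Their volumes converge to that of $M$ strictly from below, so infinitely many of the $K_n$ are distinct. By Lemma \ref{lem:continuity}, their meridian lengths converge to $\ell_M(\mu)$. Since $\epsilon$ is arbitrary, $\ell(\Sigma)$ is a limit of meridian lengths of distinct knots.

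It remains to see that $\ell(\Sigma)$ takes every value in $(2,\Lambda)$. We have $\ell(\Sigma)=e^{d/2}$, where $d$ is the least distance between distinct lifts of the horocycles of length one at $p_1,\dots,p_m$. So $\ell$ is a continuous function on each Teichm\"uller space. If $m=2$, then $\ell(\Sigma)=2$. If $m\ge3$, pinch a curve that encloses only $p_1$ and $p_2$. The pair of pants that it cuts off converges to a thrice-punctured sphere, so the upper limit of $\ell$ along this path is at most $2$. Starting from surfaces with $\ell(\Sigma)$ close to $\Lambda$, the intermediate value theorem finishes the proof.
\end{proof}

\section{Horoball packings of planar surfaces}\label{sec:packings}

This section proves Theorem \ref{thm:bounds}, as Propositions \ref{prop:lower} and \ref{prop:upper}. Both use the coordinates of Penner \cite{Penner}. Given horodisks at the vertices of an ideal polygon in $\HH^2$, the \textit{$\lambda$-length} of an edge or diagonal is $e^{d/2}$, where $d$ is the signed distance between the horodisks at its ends. These two horodisks have disjoint interiors exactly when $\lambda\ge1$. Any three positive numbers $\lambda_1,\lambda_2,\lambda_3$ are the $\lambda$-lengths of an ideal triangle, and the horocyclic arc at the corner opposite the first edge has length
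\begin{equation}\label{eq:corner}
h_1=\frac{\lambda_1}{\lambda_2\lambda_3}.
\end{equation}
Polygons glued along edges of equal $\lambda$-length, with their horocycles matched, form a complete surface.

\subsection{The lower bound}

If all $\lambda$-lengths of a triangulation equal $1$, then the horocycle at each vertex has length equal to its degree. A sphere must have vertices of degree less than $6$. Hoffman--Purcell \cite{HP} compensate for these in a subdivided icosahedron by stretching edges in the surrounding rings. We start from the same triangulation, but we delete the vertices of degree $5$ and stretch the rings unevenly.

\begin{prop}\label{prop:lower}
There is a planar surface $\Sigma$ with $\ell(\Sigma)>5.82$.
\end{prop}

\begin{proof}
Subdivide each face of an icosahedron into $15^2$ triangles in the standard way. The twelve original vertices have degree $5$, and all others have degree $6$. For $1\le k\le7$, the vertices at distance $k$ from an original vertex lie on a pentagonal \textit{ring} with $k$ edges on each side. All of these rings are disjoint. Give the $j$th edge of each side of the $k$th ring, counted counterclockwise, the $\lambda$-length $x_{k,j}$ in the following table.
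\[
\begin{array}{c|llllll}
 & j=1 & j=2 & j=3 & j=4 & j=5 & j=6\\ \hline
k=1 & 1\\
k=2 & 1.202 & 1\\
k=3 & 1.157 & 1.157 & 1\\
k=4 & 1.092 & 1.161 & 1.092 & 1\\
k=5 & 1 & 1.109 & 1.109 & 1 & 1\\
k=6 & 1 & 1 & 1.053 & 1 & 1 & 1
\end{array}
\]
Give every other edge $\lambda$-length $1$. Delete each original vertex with its five edges, and fill in the first ring with a regular ideal pentagon whose edges have $\lambda$-length $1$. By the Ptolemy relation, its diagonals have $\lambda$-length $\varphi=(1+\sqrt5)/2$, so its horocyclic arcs have length $\varphi$ by \eqref{eq:corner}. Let $\Sigma$ be the resulting surface, with any vertex chosen as $p_0$.

Every horocyclic arc in every face has length less than $2$. Placing its vertex at $\infty$ and its horocycle at height $1$, we see that the edges not incident to this vertex stay below the horocycle. So each horodisk sector is contained in its face. The sectors in one face have disjoint interiors, since all edges and diagonals have $\lambda\ge1$. Hence the horocusps of $\Sigma$ are embedded and disjoint.

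We now add up the arcs at each vertex, using \eqref{eq:corner}. A vertex of the first ring has length $\varphi+2+x_{2,1}+x_{2,2}$. For $k\ge2$, a corner of the $k$th ring and the vertex between edges $j$ and $j+1$ of a side have lengths
\[
\frac2{x_{k,1}}+\frac2{x_{k,k}}+x_{k+1,1}+x_{k+1,k+1}
\qquad\text{and}\qquad
x_{k-1,j}+\frac2{x_{k,j}}+\frac2{x_{k,j+1}}+x_{k+1,j+1},
\]
respectively. Rounded down, the values are as follows.
\[
\begin{array}{c|llllll}
 & \text{corner} & j=1 & j=2 & j=3 & j=4 & j=5\\ \hline
k=1 & 5.82003\\
k=2 & 5.8208 & 5.8208\\
k=3 & 5.8206 & 5.8202 & 5.8206\\
k=4 & 5.8315 & 5.8201 & 5.8201 & 5.8315\\
k=5 & 6 & 5.8954 & 5.8208 & 5.8954 & 6\\
k=6 & 6 & 6 & 6.0083 & 6.0083 & 6 & 6
\end{array}
\]
Every remaining vertex has length at least $6$. Thus $\ell(\Sigma)>5.82$.
\end{proof}

\subsection{The upper bound}

The bound $\Lambda\le6$ comes from B\"or\"oczky's density estimate \cite{Boroczky}, which says that the average horocycle length is at most the average degree in an ideal triangulation. This average degree tends to $6$ as the number of punctures grows. To do better, we prove a weighted form of the estimate and concentrate the weights near the vertices of degree less than $6$.

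Suppose that every puncture $v$ of $\Sigma$ has a horocusp of boundary length $\ell_v$, and that these horocusps are embedded and disjoint. Let $\mathcal T$ be a Delaunay ideal triangulation for them; it may have loops and multiple edges. We use two of its standard properties \cite{Penner}, \cite[Section 4]{Springborn}. First, the $\lambda$-lengths of each triangle are the side lengths of a Euclidean triangle. Second, if $\theta$ and $\theta'$ are the two Euclidean angles opposite an edge, then
\begin{equation}\label{eq:delaunay}
\cos\theta+\cos\theta'\ge0.
\end{equation}

By Euler's formula, $\sum_v(6-\deg v)=12$. So the number $s$ of vertices of degree at most $5$ satisfies $s\ge3$. Define the \textit{level} of a vertex to be its distance in the $1$-skeleton from the set of these $s$ vertices. Put $q=5/7$, and give each vertex $v$ of level $k$ the weight $w_v=q^k$.

\begin{lem}\label{lem:weighted}
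We have $\sum_v w_v\ell_v\le\sum_v w_v\deg v$.
\end{lem}

\begin{proof}
Consider a triangle with $\lambda$-lengths $\lambda_i\ge1$, opposite Euclidean angles $\theta_i$, and opposite vertex weights $w_i$. Since $\lambda_1=\lambda_3\cos\theta_2+\lambda_2\cos\theta_3$, equation \eqref{eq:corner} gives
\[
h_1=\frac{\cos\theta_2}{\lambda_2}+\frac{\cos\theta_3}{\lambda_3}.
\]
For an edge $e$, let $\omega_e$ be the sum of the weights at its two ends. Put $g(\lambda)=\max(1/\lambda,5/6)$. Summing over all corners and using \eqref{eq:delaunay}, we get
\[
\sum_v w_v\ell_v=\sum_e\frac{\omega_e}{\lambda_e}(\cos\theta_e+\cos\theta_e')\le\sum_e\omega_e\,g(\lambda_e)(\cos\theta_e+\cos\theta_e').
\]
Regroup the last sum by triangles. It then suffices to show that each triangle satisfies
\begin{equation}\label{eq:triangle}
\sum_{i=1}^3\omega_i\,g(\lambda_i)\cos\theta_i\ \le\ w_1+w_2+w_3=\tfrac12(\omega_1+\omega_2+\omega_3).
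\end{equation}
The levels in a triangle differ by at most one. So, up to order and scale, $(w_1,w_2,w_3)$ is $(1,1,1)$, $(7,5,5)$ or $(5,7,7)$, and $(\omega_1,\omega_2,\omega_3)$ is $(6,6,6)$, $(5,6,6)$ or $(7,6,6)$.

\smallskip
\underline{Case 1}: Suppose that every $\lambda_i$ is at most $6/5$. Then the left side of \eqref{eq:triangle} equals $\sum_i w_ih_i$. By \eqref{eq:corner} this is a convex function of $(\log\lambda_1,\log\lambda_2,\log\lambda_3)$, so we may assume that each $\lambda_i$ is $1$ or $6/5$. Up to order, $(h_1,h_2,h_3)$ is then
\[
(1,1,1),\qquad(1,1,\tfrac{25}{36}),\qquad(\tfrac56,\tfrac56,\tfrac56),\qquad\text{or}\qquad(\tfrac65,\tfrac56,\tfrac56).
\]
The first three cases are clear. The last requires $w_1/5\le(w_2+w_3)/6$, which holds because $w_2+w_3\ge\frac{10}7w_1$.

\smallskip
\underline{Case 2}: Suppose that the longest side, say $\lambda_1$, exceeds $6/5$. Then $g(\lambda_1)=5/6$. The angles $\theta_2$ and $\theta_3$ are acute and $g\le1$, so the left side of \eqref{eq:triangle} is at most $\sum_i t_i\cos\theta_i$, where $(t_1,t_2,t_3)=(\frac56\omega_1,\omega_2,\omega_3)$. For any positive $t_i$, we have Wolstenholme's inequality
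\[
\sum_i t_i\cos\theta_i\ \le\ T:=\frac12\left(\frac{t_2t_3}{t_1}+\frac{t_1t_3}{t_2}+\frac{t_1t_2}{t_3}\right).
\]
(To see this, expand $|\sum_i u_i/t_i|^2\ge0$, where the $u_i$ are the outward unit normals to the sides.) There are five possibilities, listed below with $T$ rounded up.
\[
\begin{array}{c|ccccc}
(\omega_1;\omega_2,\omega_3) & (6;6,6) & (5;6,6) & (6;5,6) & (7;6,6) & (6;7,6)\\ \hline
T & 8.60 & 8.49 & 8.09 & 8.92 & 9.26\\
\frac12(\omega_1+\omega_2+\omega_3) & 9 & 8.5 & 8.5 & 9.5 & 9.5
\end{array}
\]
In each of them, \eqref{eq:triangle} holds.
\end{proof}

To use Lemma \ref{lem:weighted}, we need to control the total weight. Let $n_k$ be the number of vertices of level $k$, so that $n_0=s$.

\begin{lem}\label{lem:growth}
For every $k\ge1$, we have $n_k\le6ks$.
\end{lem}

\begin{proof}
Let $a_k$, $b_k$ and $f_k$ count the triangles whose corners have levels $(k,k,k+1)$, $(k,k+1,k+1)$ and $(k,k,k)$, respectively. Let $\mathcal B_k$ be the subcomplex of cells all of whose vertices have level at most $k$, and let $\chi_k$ be its Euler characteristic. Set $b_{-1}=\chi_{-1}=0$.

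If $\mathcal B_k$ has $F$ triangles, then it has $(3F+a_k)/2$ edges, and the degrees of its vertices add up to $3F+2a_k+b_k$. Therefore
\[
\sum_{v\in\mathcal B_k}(6-\deg v)=6\chi_k+a_k-b_k.
\]
The left side is at least $12$, because every vertex outside $\mathcal B_k$ has degree at least $6$. So
\begin{equation}\label{eq:one}
b_k\le a_k+6\chi_k.
\end{equation}
There are $a_{k-1}+b_{k-1}$ edges joining levels $k-1$ and $k$, the same as the number of triangles meeting both levels. There are $(b_{k-1}+a_k+3f_k)/2$ edges within level $k$. Hence $\chi_k-\chi_{k-1}=n_k-(b_{k-1}+a_k+f_k)/2$, and so
\begin{equation}\label{eq:two}
a_k+2\chi_k\le2\chi_{k-1}+2n_k-b_{k-1}.
\end{equation}

For $k\ge1$, let $z_k$ count the vertices of level $k$ all of whose edges lead to level $k-1$. Any other vertex of level $k$ has both an edge that leads to level $k-1$ and an edge that does not. It therefore occupies at least two corners of triangles of type $(k-1,k,k)$, and each such triangle has two corners of level $k$. This gives the first inequality in
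\begin{equation}\label{eq:three}
n_k\le b_{k-1}+z_k,\qquad\chi_{k-1}+z_k\le s.
\end{equation}
For the second, add the open stars of the $z_k$ vertices to $\mathcal B_{k-1}$. The result is a subcomplex of the sphere with Euler characteristic $\chi_{k-1}+z_k$. It has at most $s$ components, since each contains a vertex of level $0$. If it is a proper subcomplex, then its Euler characteristic is at most $s$. Otherwise its Euler characteristic is $2<s$.

By \eqref{eq:two} and \eqref{eq:three}, we have $a_k+2\chi_k\le b_{k-1}+2s$ for $k\ge1$. For $k=0$, the same inequality is \eqref{eq:two} itself. Combining it with \eqref{eq:one} and \eqref{eq:three} gives
\[
b_k+z_{k+1}\le b_{k-1}+2s+4\chi_k+z_{k+1}\le b_{k-1}+6s.
\]
By induction, $n_{k+1}\le b_k+z_{k+1}\le6(k+1)s$.
\end{proof}

\begin{prop}\label{prop:upper}
Every planar surface satisfies $\ell(\Sigma)<6-\frac4{749}$.
\end{prop}

\begin{proof}
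Put $\eta=4/749$, and suppose that $\ell(\Sigma)\ge6-\eta$. Give $p_1,\dots,p_m$ horocusps of length $6-\eta$, and give $p_0$ a small horocusp disjoint from them. By Lemma \ref{lem:growth},
\[
\sum_vw_v\le s\Big(1+6\sum_{k\ge1}kq^k\Big)=\frac{107}2\,s.
\]
Vertices of level $0$ have weight $1$ and degree at most $5$. All other vertices have weight at most $q$ and degree at least $6$. Hence
\[
\sum_vw_v(\deg v-6)\le q\sum_v(\deg v-6)-(1-q)s=-\frac{60}7-\frac27\,s.
\]
Now apply Lemma \ref{lem:weighted}. The vertex $p_0$ has weight at most $1$ and positive length, so it contributes an error of at most $6$, and
\[
0\le\sum_vw_v(\deg v-\ell_v)\le\sum_vw_v(\deg v-6)+\eta\sum_vw_v+6\le-\frac{60}7-\frac27\,s+\frac27\,s+6<0.
\]
This contradiction proves the proposition, and completes the proof of Theorem \ref{thm:bounds}.
\end{proof}

We do not expect either estimate to be optimal. By Theorem \ref{thm:reduction}, any improvement for surfaces carries over to knots without loss, which leaves the following question.

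\begin{ques}
What is the exact value of $\Lambda$? Is it attained by a planar surface, or by the meridian of a knot in $\Sp^3$?
\end{ques}

\end{document}
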